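\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Lr}[1]{Lemma~\ref{#1}}
\newcommand{\Tr}[1]{Theorem~\ref{#1}}
\newcommand{\Sr}[1]{Section~\ref{#1}}

\begin{document}

\title{The Max-Flow Min-Cut Theorem for Arbitrary Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every network, of any cardinality, has a flow and a cut such that the flow saturates the cut and vanishes on the reverse cut. This was conjectured by Aharoni, Berger, Georgakopoulos, Perlstein and Spr\"ussel, who proved the countable case. The flow can be chosen so that no part of it comes from infinity. Moreover, for every $\varepsilon>0$ the same cut is saturated up to a factor $1-\varepsilon$ by a sum of flows along finite paths that avoid the reverse cut. The corresponding statement for $\varepsilon=0$ is known to be false.
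\end{abstract}
\maketitle

\section{Introduction}

Aharoni and Berger \cite{AB} confirmed a conjecture of Erd\H{o}s by proving:

\begin{theorem}\label{menger}
For any two vertex sets $A,B$ of a digraph there is a family of disjoint $A$--$B$ paths from each of which one can pick a single vertex so that the picked vertices separate $A$ from $B$.
\end{theorem}

For networks with real capacities, the analogous relation between a flow and a cut is \emph{orthogonality}: the flow uses all the capacity of the cut, and none of the capacity of the reverse cut. Aharoni, Berger, Georgakopoulos, Perlstein and Spr\"ussel \cite{ABGPS} proposed the following infinite Max-Flow Min-Cut (MFMC) theorem.

\begin{conjecture}\label{conj}
Every network has a flow and a cut that are orthogonal.
\end{conjecture}

The main theorem of \cite{ABGPS} is the countable case. Lochbihler \cite{Loch} later verified it formally, repairing several steps of the proof. For integer capacities the conjecture follows from \Tr{menger}. To our knowledge the general case has remained open.

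A flow in an infinite network may disappear to infinity, and it may also arrive from there. A flow that is a sum of flows along finite source--sink paths is called \emph{mundane}. It is shown in \cite{ABGPS} that countable networks without infinite trails have an orthogonal pair with a mundane flow, and that some locally finite network has no such pair.

We prove Conjecture~\ref{conj} in a form that also says how close to mundane the flow can be. Call a flow \emph{rooted} if it is a superposition of trails that start at the source and either end at the sink or go on forever (see \Sr{sec:defs}).

\begin{theorem}\label{main}
Every network $(D,c,s,t)$ has an $s$--$t$ cut $F$ such that
\begin{enumerate}
\item[(i)] some rooted flow is orthogonal to $F$; and
\item[(ii)] for every $0<\varepsilon<1$ some mundane flow equals $(1-\varepsilon)c$ on $F$ and vanishes on the reverse cut.
\end{enumerate}
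\end{theorem}

The network just mentioned \cite[Example~7.6]{ABGPS} shows that neither the infinite trails in (i) nor the $\varepsilon$ in (ii) can be dispensed with. Both the rootedness in (i) and statement (ii) go beyond \cite{ABGPS} already for countable networks. So does the following consequence.

\begin{corollary}\label{cor}
If a network has no infinite trail starting at $s$, or no infinite trail ending at $t$, then it has an orthogonal pair of a cut and a mundane flow.
\end{corollary}

We use the language of waves and hindrances from \cite{AB,ABGPS}, except that our waves are not allowed to draw flow from infinity. Sections~\ref{sec:vx} and~\ref{sec:waves} reduce \Tr{main} to a statement about unhindered webs. In \Sr{sec:one} we show how to serve one vertex without creating a hindrance, a strategy that goes back to Podewski and Steffens \cite{PS}. In \Sr{sec:pieces} we cut an unhindered web into countable pieces, and in Sections~\ref{sec:orth} and~\ref{sec:mundane} we link the pieces.

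The key step is \Lr{deletion}, which says that deleting a typical set of vertices from an unhindered web leaves it unhindered. The use of stationary sets and of ``popular'' vertices for such purposes comes from \cite{ANS,Ah84,AB}. Jo\'o \cite{JooLC} proves a lemma in the same spirit along a chain of elementary submodels, and Soukup \cite{Sou} describes the general method of decomposing graphs by elementary submodels. Our lemma concerns all vertex sets of size less than a given regular cardinal, rather than the members of one chain. As a result, no singular compactness argument is needed. We use neither \Tr{menger} nor the countable case of Conjecture~\ref{conj}.

\section{Definitions and Notation}\label{sec:defs}

Digraphs have no loops. Paths are finite and may consist of one vertex; in a digraph they are directed. A \emph{ray} is a sequence $v_0,v_1,\dots$ of distinct vertices such that every $v_iv_{i+1}$ is an edge. If instead every $v_{i+1}v_i$ is an edge, it is a \emph{backward ray ending at} $v_0$. Its \emph{tails} are the sequences $v_n,v_{n+1},\dots$. A \emph{trail} is a directed walk with no repeated edge. The \emph{line digraph} of $D$ has vertex set $E(D)$, and an edge from $e$ to $e'$ whenever the head of $e$ is the tail of $e'$. Its paths and rays are trails of $D$.

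For a function $f$ with values in $\R_+=[0,\infty)$ we put $f[Y]=\sum_{y\in Y}f(y)$. If this sum is finite, then only countably many of its terms are non-zero. The sets of edges entering and leaving $v$ are $IN(v)$ and $OUT(v)$, and $d_f^-(v)=f[IN(v)]$, $d_f^+(v)=f[OUT(v)]$.

\begin{definition}
A \emph{network} $(D,c,s,t)$ consists of a digraph $D=(V,E)$, a function $c:E\to\R_+$, and distinct vertices $s,t$ with $IN(s)=OUT(t)=\emptyset$. A \emph{flow} is a function $f:E\to\R_+$ with $f\le c$ and $d_f^-(v)=d_f^+(v)$ for $v\ne s,t$. If $s\in U\subseteq V\setminus\{t\}$, then the edges from $U$ to $V\setminus U$ form an \emph{$s$--$t$ cut}, and the edges from $V\setminus U$ to $U$ form its \emph{reverse cut}. A flow is \emph{orthogonal} to the cut if it equals $c$ on the cut and $0$ on the reverse cut. It is \emph{mundane} if it is a sum of non-negative multiples of characteristic functions of edge sets of $s$--$t$ paths.
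\end{definition}

A flow can branch so often that no single ray carries a positive amount. We therefore describe superpositions by measures.

\begin{definition}
A \emph{stream} in a digraph is a family $\mu=(\mu_v)$ indexed by the vertices, where $\mu_v$ is a finite Borel measure on the paths and rays that start at $v$ and lie in some countable subgraph depending on $v$. The \emph{load} of $\mu$ on a vertex or edge $x$ is $\sum_v\mu_v\{P:x\in P\}$. The stream is \emph{mundane} if the rays have measure zero; it is then simply an assignment of weights to paths.
\end{definition}

When we say which paths and rays a stream consists of, we ignore null sets. A flow $f$ is \emph{rooted} if some stream in the line digraph, consisting of $OUT(s)$--$IN(t)$ paths and of rays starting in $OUT(s)$, has load $f(e)$ on every $e\in E$.

Streams will be obtained from the familiar random walk decomposition of a flow.

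\begin{lemma}\label{trace}
Let $h:E\to\R_+$ and $\sigma,\tau:V\to\R_+$ satisfy
\[
\sigma(v)+d_h^-(v)\le\tau(v)+d_h^+(v)=:m(v)<\infty\qquad(v\in V).
\]
Then there is a stream $\mu$ in which $\mu_v$ has total mass $\sigma(v)$, all finite paths end at vertices with $\tau>0$, and the loads are at most $m$ on vertices and at most $h$ on edges.
\end{lemma}

\begin{proof}
Consider the random walk that, at $v$, stops with probability $\tau(v)/m(v)$ and takes the edge $e\in OUT(v)$ with probability $h(e)/m(v)$. Start it with mass $\sigma(v)$ at each $v$. It visits only vertices with $m>0$, and from each start it can reach only countably many vertices. Let $r_n(v)$ be the number of visits to $v$ before time $n$, integrated over all walks. Then $r_0=0$, and by induction
\[
r_{n+1}(v)=\sigma(v)+\sum_{u:\,h(uv)>0}r_n(u)\frac{h(uv)}{m(u)}\le\sigma(v)+d_h^-(v)\le m(v).
\]
So the integrated number of visits to $v$ is at most $m(v)$, and that of traversals of $e$ is at most $h(e)$. In particular almost every walk visits each vertex finitely often. Erase its loops, by always continuing from the last visit to the current vertex. This gives a ray or a path with the same endvertices, and does not increase any load.
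\end{proof}

\section{A vertex version}\label{sec:vx}

A \emph{weighted web} $\Gamma=(D,A,B,w)$ consists of a digraph $D=(V,E)$ without parallel edges, sets $A,B\subseteq V$ such that no edge enters $A$ or leaves $B$, and a function $w:V\to\R_+$.

\begin{definition}
Let $0<\lambda\le1$. A \emph{$\lambda$-linkage} of $\Gamma$ is a stream, consisting of $A$--$B$ paths and of rays starting in $A$, whose load is at most $w(v)$ on every $v\in V$ and is $\lambda w(a)$ on every $a\in A$.
\end{definition}

For $X\subseteq V\setminus B$, let $S(X)$ be the set of vertices outside $X$ that belong to $A$ or receive an edge from $X$. The \emph{quotient} $\Gamma/X$ arises by deleting $X$ and all edges entering $S(X)$, and replacing $A$ by $S(X)$. A \emph{filling} of $X$ is a mundane stream of $A$--$S(X)$ paths, each lying in $X$ except for its last vertex, whose vertex loads are at most $w$ and equal $w$ on $S(X)$.

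\begin{theorem}\label{vertex}
In every weighted web $\Gamma$ there is a set $X\subseteq V\setminus B$ that has a filling, and for which $\Gamma/X$ has a $1$-linkage and, for every $\lambda\in(0,1)$, a mundane $\lambda$-linkage.
\end{theorem}

\begin{proof}[Proof of \Tr{main} and Corollary~\ref{cor} from \Tr{vertex}]
As in \cite{ABGPS}, let $\Gamma$ be the line digraph of the network, with $A=OUT(s)$, $B=IN(t)$ and $w=c$. Take $X$ as in \Tr{vertex} and put $S=S(X)$. Let $U$ consist of $s$ and the heads of the edges in $X$. Then $t\notin U$, and every edge with tail in $U$ lies in $X\cup S$. The cut $F$ determined by $U$ is thus contained in $S$.

Fix a filling of $X$ and a $\lambda$-linkage $\mu$ of $\Gamma/X$. If the filling gives weight $q>0$ to a path ending at $y\in S$, continue that path according to the measure $q\mu_y/w(y)$. We obtain a stream of trails from $s$, each infinite or ending at $t$. Its load $f$ satisfies $f\le c$, and $f=\lambda c$ on $S$. Each trail enters and leaves any vertex other than $s,t$ equally often, so $f$ is a rooted flow.

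Each of these trails starts with edges of $X$, then uses one edge of $S$, and afterwards avoids $X\cup S$. Its edges up to and including the one in $S$ have their tails in $U$, and its later edges do not. Since $t\notin U$, the trail never re-enters $U$. Hence $f$ vanishes on the reverse cut, and $\lambda=1$ gives (i).

If $\mu$ is mundane, then every trail is finite and contains exactly one edge of $F$. Replace it by an $s$--$t$ path within its edge set. This path still contains the edge of $F$, so we get a mundane flow that is at most $f$ and agrees with $f$ on $F$. Taking $\lambda=1-\varepsilon$ gives (ii).

If no infinite trail starts at $s$, then all trails are finite also for $\lambda=1$, and the same replacement proves the first case of the corollary. The second case follows by reversing all edges and exchanging $s$ and $t$.
\end{proof}

\section{Grounded waves and hindrances}\label{sec:waves}

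Following \cite{Ah83,ABGPS}, we pass to a bipartite graph $G$, determined by $D$ and $B$. Its sides are $V^+=\{v^+:v\in V\setminus B\}$ and $V^-=\{v^-:v\in V\}$. For each $uv\in E$ it has an edge $u^+v^-$, which we identify with $uv$. For each $v\notin B$ it also has an \emph{idle} edge $v^+v^-$. The neighbourhood of a set $X\subseteq V^+$ is denoted by $\partial X$.

A \emph{weighting} is any function $w:V^+\cup V^-\to\R_+$. A weighted web defines a weighting, also denoted by $w$: both copies of $v$ get the weight of $v$, except that $w(a^-)=0$ for $a\in A$.

For $g:E(G)\to\R_+$, let $d_g(z)$ be the sum of $g$ over the edges at $z$. We call $g$ a \emph{current} (for $w$) if $d_g\le w$. It \emph{saturates} $z$ if $d_g(z)=w(z)$. For $X\subseteq V^+$, an \emph{$X$-current} is a current that vanishes on all edges not incident with $X$. Its \emph{surplus} is $(w-d_g)[X]$ and its \emph{deficit} is $(w-d_g)[\partial X]$.

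A path in $G$, traversed in a given direction, is \emph{alternating} for $g$ if $g$ is positive on each of its steps from $V^-$ to $V^+$. To \emph{shift} $g$ by $\eta$ along the path is to subtract $\eta$ on these steps and add $\eta$ on the others. This changes $d_g$ only at the two ends.

\begin{definition}
An \emph{influx} of a current $g$ is a non-zero finite Borel measure on the backward rays of $D$ that lie in the support of $g$ and end at some fixed vertex, such that the rays through any edge $e$ have measure at most $g(e)$. A current is \emph{grounded} if it has no influx.
\end{definition}

All these rays lie in one countable subgraph, since each vertex meets only countably many edges of the support. A current that is at most a grounded current on $E$ is itself grounded.

\begin{lemma}\label{tails}
Let $g$ be a current, and let $E_i$ $(i\in I)$ be disjoint subsets of $E$ such that the restriction of $g$ to each $E_i$ is grounded. If every backward ray in the support of $g$ has a tail within some $E_i$, then $g$ is grounded.
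\end{lemma}

\begin{proof}
The rays of an influx meet only countably many of the $E_i$. So there are $n,v,i$ for which the rays whose $n$th tail ends at $v$ and lies in $E_i$ have positive measure. Mapping these rays to their $n$th tails gives an influx of the restriction to $E_i$.
\end{proof}

In particular, groundedness is not affected by changing finitely many values.

\begin{definition}
A \emph{wave} is a pair $(X,g)$ in which $g$ is a grounded $X$-current saturating $\partial X$. It is a \emph{hindrance} if some vertex of $X$ is unsaturated. A weighting, or the weighted web defining it, is \emph{unhindered} if it has no hindrance.
\end{definition}

Lowering weights on $V^+$ clearly keeps a weighting unhindered.

Let $g_i$ be an $X_i$-current for each $i$ in a well-ordered set, and put $X=\bigcup X_i$. For $y\in\partial X$ let $\ell(y)$ be the least $i$ with $y\in\partial X_i$. The \emph{combination} of the $g_i$ is the function that agrees with $g_{\ell(y)}$ on the edges at $y$, for each $y\in\partial X$, and is zero elsewhere.

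\begin{lemma}\label{combine}
The combination $g$ is an $X$-current. If $i$ is the first index, then $g$ agrees with $g_i$ on all edges at $X_i$. If all the $g_i$ are grounded, then so is $g$. In particular, a combination of waves is a wave.
\end{lemma}

\begin{proof}
Let $x\in X$, and let $i$ be least with $x\in X_i$. Every neighbour $y$ of $x$ has $\ell(y)\le i$, and $g(xy)>0$ forces $\ell(y)=i$. So $d_g(x)\le d_{g_i}(x)$, and the first two claims follow.

Let $v_0,v_1,\dots$ be a backward ray in the support of $g$. Then $v_{j+1}^+\in X_{\ell(v_j^-)}$, so the idle edge at $v_{j+1}$ gives $\ell(v_{j+1}^-)\le\ell(v_j^-)$. Hence $\ell(v_j^-)$ is eventually constant. Apply \Lr{tails} with $E_i=\{uv\in E:\ell(v^-)=i\}$.
\end{proof}

\begin{lemma}\label{maxwave}
Given a weighted web $\Gamma$, let $X$ be the set of all $v$ such that $v^+\in Y$ for some wave $(Y,g)$. Then $X$ has a filling and $\Gamma/X$ is unhindered.
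\end{lemma}

\begin{proof}
Put $X^+=\{v^+:v\in X\}$. By \Lr{combine} there is a wave $(X^+,g)$. Let $h$ be the restriction of $g$ to $E$. Let $\sigma$ equal $w$ on $S(X)$ and let $\tau$ equal $w$ on $A$, both being zero elsewhere. Then
\[
\sigma(v)+d_h^+(v)\le\tau(v)+d_h^-(v)\le w(v)\qquad(v\in V).
\]
Indeed, for $v\in A\cup S(X)$ the middle term is $w(v)$, and $d_h^+=0$ on $S(X)$. For $v\in X\setminus A$ it is $w(v)-g(v^+v^-)\ge d_h^+(v)$. For other $v$ the first two terms vanish. Apply \Lr{trace} to the reverse of $D$. The resulting stream is mundane because $g$ is grounded, and reversing its paths gives a filling.

Now let $(Y,g')$ be a wave of $\Gamma/X$. Then $g'$ is a grounded $Y$-current also in $\Gamma$. Consider a vertex $v^-\in\partial Y\setminus\partial X^+$ of $G$. Either $v\in A$ and $w(v^-)=0$, or $v\notin X\cup S(X)$ and $g'$ saturates $v^-$. So the combination of $g$ and $g'$ is a wave of $\Gamma$ on $X^+\cup Y$. By the definition of $X$, the set $Y$ is empty.
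\end{proof}

\Tr{vertex} is thus a consequence of the following theorem, whose proof occupies the rest of the paper.

\begin{theorem}\label{link}
An unhindered weighted web has
\begin{enumerate}
\item[(i)] a $1$-linkage; and
\item[(ii)] a mundane $\lambda$-linkage for every $\lambda\in(0,1)$.
\end{enumerate}
\end{theorem}

Vertices of $A\cap B$ are isolated and are linked by trivial paths, so from now on we assume $A\cap B=\emptyset$.

\section{Serving a single vertex}\label{sec:one}

In this section and the next, $w$ is an arbitrary weighting.

Our first lemma is related to \cite[Lemma~6.7]{ABGPS} and to a theorem of Jo\'o on disjoint paths \cite{JooH}. The difficulty is that infinitely many augmentations can create an influx. We prevent this by augmenting as in the primal--dual method for minimum cost flows \cite{FF}, with a unit cost for exceeding the original current.

\begin{lemma}\label{deficit}
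Let $w$ be unhindered, and let $g$ be a grounded $X$-current of finite deficit. Then the surplus of $g$ is at most its deficit, and some $X$-current saturates $X$.
\end{lemma}

\begin{proof}
Put $b(e)=g(e)$ for $e\in E$, and $b(e)=\infty$ for idle edges $e$. Call a pair of an $X$-current $f$ and a function $p:X\cup\partial X\to\N$ \emph{$n$-admissible} if the following hold.
\begin{enumerate}
\item[(a)] For every edge $xy$ with $x\in X$ we have $p(y)\le p(x)+1$, and $f(xy)$ lies in the interval
\[
I(xy)=\begin{cases}
\{0\}&\text{if }p(y)<p(x),\\
[0,b(xy)]&\text{if }p(y)=p(x),\\
[b(xy),\infty)&\text{if }p(y)=p(x)+1.
\end{cases}
\]
\item[(b)] We have $p=0$ at the unsaturated vertices of $X$, and $p=n$ at the unsaturated vertices of $\partial X$.
\end{enumerate}
For an idle edge, (a) forces $p(y)\le p(x)$. The pair $(f_0,p_0)=(g,0)$ is $0$-admissible.

Suppose that $(f_n,p_n)$ is $n$-admissible. Keeping $p_n$ fixed, we modify the current. Call a path in $G[X\cup\partial X]$ \emph{usable} if a small positive shift along it keeps all values in their intervals. As long as some usable path leads from an unsaturated vertex of $X$ to an unsaturated vertex of $\partial X$, shift along it by a positive amount that preserves admissibility. Continue transfinitely, taking limits at limit steps.

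These limits exist, for the following reason. A shift by $\eta$ lowers the deficit by $\eta$, so the amounts of all shifts, over all $n$, add up to at most the deficit of $g$. In particular there are only countably many shifts. A shift by $\eta$ changes the values at any one vertex by at most $2\eta$ in total. So the values converge, and the degrees converge to the degrees of the limit. Since the intervals are closed and degrees never decrease, admissibility is preserved.

Let $f_{n+1}$ be the current with which this process stops. Let $R$ be the set of vertices that can now be reached by usable paths from unsaturated vertices of $X$. Define $p_{n+1}$ by adding $1$ to $p_n$ outside $R$. If $x\in R$ and $y\notin R$, then $f_{n+1}(xy)$ is the upper end of its interval. If $x\notin R$ and $y\in R$, then it is the lower end. In both cases (a) remains true. As $R$ contains no unsaturated vertex of $\partial X$, the new pair is $(n+1)$-admissible.

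Let $f=\lim f_n$, which is an $X$-current for the reason given above, and let $p=\lim p_n\le\infty$. Put $X'=\{x\in X:p(x)<\infty\}$, and let $f'$ be the restriction of $f$ to the edges at $X'$. We claim that $(X',f')$ is a wave.

Let $y\in\partial X'$. By (a) we have $p(y)<\infty$, so by (b) the vertex $y$ is saturated by $f_n$ for large $n$, and hence by $f$. If $f(xy)>0$, then $f_n(xy)>0$ for large $n$, so $p(x)\le p(y)$ and $x\in X'$. Thus $f'$ saturates $\partial X'$.

Along a backward ray $v_0,v_1,\dots$ in the support of $f'$, condition (a) gives
\[
p(v_{j+1}^-)\le p(v_{j+1}^+)\le p(v_j^-)<\infty,
\]
and the second inequality is strict if $f(v_{j+1}v_j)>g(v_{j+1}v_j)$. So the ray has a tail within $\{e\in E:f'(e)\le g(e)\}$. By \Lr{tails}, $f'$ is grounded, which proves the claim.

A vertex of $X$ that is unsaturated by $f$ was unsaturated throughout, and so lies in $X'$. As $w$ is unhindered, there is no such vertex. Hence $f$ saturates $X$. The surplus of $g$ therefore equals the sum of all shifts, which is at most the deficit of $g$.
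\end{proof}

The current found in \Lr{deficit} need not be grounded. However, an influx can be used to free some capacity.

\begin{lemma}\label{forced}
Suppose that some $X$-current saturates $X$, and that every such current also saturates a vertex $y\in\partial X$ with $w(y)>0$. Then there is a wave $(X',g)$ with $X'\subseteq X$ and $y\in\partial X'$.
\end{lemma}

\begin{proof}
Any $X$-current that saturates $X$ also saturates all vertices of $V^-$ reachable from $y$ by its alternating paths. Otherwise a small shift would make $y$ unsaturated.

Fix such a current $f$. Let $X'$ be the set of vertices of $X$ reachable from $y$ by alternating paths, and let $g$ be the restriction of $f$ to the edges at $X'$. Then $y\in\partial X'$, and $g$ saturates $\partial X'$.

Suppose that $g$ has an influx $\mu$, whose rays end at $v$. Then $v^-\in\partial X'$. Subtract $\frac12\mu\{P:e\in P\}$ from $f(e)$ for each $e\in E$, and add $\frac12\mu\{P:u\in P\}$ on the idle edge at each $u\ne v$. Every vertex of a ray other than $v$ has one entering and one leaving edge on it. So the degree of $v^-$ drops and no other degree changes. The result is an $X$-current that saturates $X$ but not $v^-$. It is at least $f/2$, so $v^-$ is still reachable from $y$. This contradicts the first paragraph.
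\end{proof}

\begin{lemma}\label{serve}
Let $w$ be unhindered and let $a\in V^+$. Then there are a current $h$ with $d_h(a)\ge w(a)/2$ and an unhindered weighting $w'\le w-d_h$ that equals $w-d_h$ on $V^+$.
\end{lemma}

\begin{proof}
Call an $\{a\}$-current $h$ \emph{safe} if $w-d_h$ is unhindered. The supremum $h$ of a chain of safe currents is safe. Indeed, suppose that $w-d_h$ has a hindrance of surplus greater than $\eta>0$. Choose $h'$ in the chain with $d_h(a)-d_{h'}(a)<\eta$. For $w-d_{h'}$, the current of the hindrance has surplus greater than $\eta$ and deficit less than $\eta$, contrary to \Lr{deficit}.

By Zorn's lemma there is a maximal safe current $h_0$, and it suffices to prove the lemma for $w-d_{h_0}$. So we assume that no non-zero $\{a\}$-current is safe. We may also assume that $w(a)>0$.

Call $X\subseteq V^+\setminus\{a\}$ \emph{tight} if there are grounded $X$-currents of arbitrarily small deficit. The deficit of a combination is at most the sum of the deficits, so countable unions of tight sets are tight.

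\begin{assertion}\label{as1}
Every neighbour $y$ of $a$ with $w(y)>0$ lies in $\partial X_y$ for some tight set $X_y$.
\end{assertion}

For all large $n$, lowering $w$ by $1/n$ at $a$ and at $y$ produces a weighting with a hindrance $(X_n,g_n)$. We have $a\notin X_n$, since otherwise adding $1/n$ on $ay$ would give a hindrance for $w$. We have $y\in\partial X_n$, since otherwise $(X_n,g_n)$ itself would be one. Let $X_y=\bigcup X_n$. Combining these currents with $g_n$ placed first gives a grounded $X_y$-current of deficit $1/n$. This proves the assertion.

For tight $X$, let $w_X$ be obtained from $w$ by setting the weights on $X\cup\partial X$ to zero.

\begin{assertion}\label{as2}
If $X$ and $X'$ are tight, then $w_X$ is unhindered, and some $(X'\setminus X)$-current for $w_X$ saturates $X'\setminus X$.
\end{assertion}

Suppose that $(Y,g)$ is a hindrance for $w_X$; we may assume $Y\cap X=\emptyset$. Combine a grounded $X$-current of deficit less than $\eta$ with $g$. For $w$, the result has deficit less than $\eta$ and surplus at least that of the hindrance. For small $\eta$ this contradicts \Lr{deficit}. Next, take a grounded $X'$-current of finite deficit and set it to zero on the edges at $\partial X$. This is a grounded $(X'\setminus X)$-current for $w_X$ of finite deficit, so \Lr{deficit} completes the proof of the assertion.

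Call $(X,f)$ a \emph{settlement} if $X$ is tight and $f$ is an $(X\cup\{a\})$-current that saturates $X$ and uses only edges incident with $\partial X$. For example, $(\emptyset,0)$ is a settlement. If some settlement has $d_f(a)\ge w(a)/2$, then we are done: take $h=f$, and obtain $w'$ from $w_X$ by subtracting $d_f(a)$ at $a$.

Suppose then that the supremum $m$ of $d_f(a)$ over all settlements is at most $w(a)/2$. By Assertion~\ref{as2}, a settlement extends to any larger tight set without changing $d_f(a)$. Taking a countable union, we find a single tight set $X$ that has settlements with $d_f(a)$ arbitrarily close to $m$.

Let $y$ be a neighbour of $a$ with $w_X(y)>0$, and put $Y=X_y\setminus X$. Then $y\in\partial Y$. By Assertion~\ref{as2} there is a $Y$-current $k$ for $w_X$ that saturates $Y$. Every such $k$ saturates $y$. For otherwise we could add to any settlement on $X$ both $k$ and the fixed positive amount
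\[
\min\{w(y)-d_k(y),\,w(a)/2\}
\]
on the edge $ay$. This would give settlements on $X\cup X_y$ exceeding $m$.

By \Lr{forced}, applied to $w_X$, each such $y$ is therefore saturated by a wave whose vertex set avoids $a$. Let $(Y^*,g)$ be a combination of these waves. Then $(Y^*\cup\{a\},g)$ is a hindrance for $w_X$, contrary to Assertion~\ref{as2}.
\end{proof}

\section{Cutting a web into countable pieces}\label{sec:pieces}

We say that $v^+$ and $v^-$ \emph{lie in} a set $Z\subseteq V$ if $v\in Z$. The weighting $w-Z$ is zero on the vertices lying in $Z$, and equals $w$ elsewhere.

Let $\theta\le|V|$ be a regular uncountable cardinal, and let $[V]^{<\theta}$ be the set of subsets of $V$ of size less than $\theta$. A subset of $[V]^{<\theta}$ is a \emph{club} if it is cofinal under inclusion and closed under unions of chains of length less than $\theta$. It is \emph{stationary} if it meets every club. We use two facts \cite[Chapter~8]{Jech}. First, an intersection of fewer than $\theta$ clubs is a club. Second, a function that picks an element of each member of a stationary set is constant on a stationary subset (\emph{pressing down}).

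A set $Z\subseteq V$ is \emph{closed under} a current $g$ if no edge of the support of $g$ has exactly one end lying in $Z$. Since every vertex meets only countably many such edges, the sets in $[V]^{<\theta}$ that are closed under $g$ form a club.

\begin{lemma}\label{deletion}
If $w$ is unhindered, then $w-Z$ is unhindered for all $Z$ in some club of $[V]^{<\theta}$.
\end{lemma}

A hindrance for $w-Z$ fails to be one for $w$ only because it has unsaturated neighbours in $Z$. We shall take a long sequence of such hindrances, and saturate these neighbours from the surpluses of later members of the sequence.

\begin{proof}
Suppose that the set $\mathcal S$ of those $Z$ for which $w-Z$ has a hindrance is stationary. For each $Z\in\mathcal S$ fix a hindrance $(X_Z,g_Z)$ and an unsaturated vertex $a_Z\in X_Z$. Restricting to the vertices reachable from $a_Z$ by alternating paths leaves a hindrance. So we may assume that all of $X_Z\cup\partial X_Z$ is reachable. Then no vertex of $X_Z$ lies in $Z$, and an alternating path from $a_Z$ can have only its last vertex in $Z$. We regard $g_Z$ as a current for $w$. It saturates the vertices of $\partial X_Z$ outside $Z$, and vanishes at all vertices in $Z$.

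For $v\in Z$ and an integer $k\ge1$, say that $Z$ \emph{feeds} $(v,k)$ if $w(a_Z)-d_{g_Z}(a_Z)\ge1/k$ and some alternating path from $a_Z$ to $v^-$ has $g_Z\ge1/k$ on all its steps from $V^-$ to $V^+$. If $v\in Z$ and $v^-\in\partial X_Z$, then $Z$ feeds $(v,k)$ for some $k$.

Call a pair \emph{popular} if the sets that feed it form a stationary set. By pressing down, and since $k$ has only countably many values, the sets that feed an unpopular pair form a non-stationary set. Remove them from $\mathcal S$. Now every pair fed by a member of $\mathcal S$ is fed by stationarily many members.

\smallskip\noindent\emph{The sequence.}
We choose $Z_\alpha\in\mathcal S$ for $\alpha<\theta$ recursively, writing $X_\alpha,g_\alpha,a_\alpha$ for the objects attached to $Z_\alpha$. At some stages we also choose a path $P_\alpha$. Split $\theta\setminus\{0\}$ into $\theta$ unbounded sets. Whenever a pair is fed for the first time by a chosen set, assign to it one of these unbounded sets that has not been used. At any stage fewer than $\theta$ of them are in use. We require:
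\begin{enumerate}
\item[(a)] for all $\beta<\alpha$, the set $Z_\alpha$ contains $Z_\beta$ and is closed under $g_\beta$, and $a_\beta$ and the vertices of $P_\beta$ (if defined) lie in $Z_\alpha$;
\item[(b)] if $\alpha$ belongs to a set already assigned to a pair, then $Z_\alpha$ feeds that pair, and $P_\alpha$ is a path witnessing this.
\end{enumerate}
The sets satisfying (a) form a club, so the choice is possible. No path is chosen at stage $0$.

For $\alpha\le\theta$ put $W_\alpha=\bigcup_{\beta<\alpha}Z_\beta$, and let $Z_\theta=V$. The \emph{layers} $L_\alpha=Z_\alpha\setminus W_\alpha$ $(\alpha\le\theta)$ partition $V$. If $\beta\le\gamma$, then $Z_\gamma$ is closed under $g_\beta$. Hence $L_\alpha$ is closed under $g_\beta$ whenever $\beta<\alpha$.

\smallskip\noindent\emph{A current on the layers.}
For $\alpha\le\theta$ let $h_\alpha$ be a combination of the $g_\beta$ with $\beta<\alpha$, where $g_\gamma$ is placed first if $\alpha=\gamma+1$. Then $h_\alpha$ is grounded and $L_\alpha$ is closed under it. Let $f$ agree with $h_\alpha$ on the edges inside $L_\alpha$, for each $\alpha$, and vanish on edges between layers. Then $f$ is an $X$-current for $X=\bigcup_{\alpha<\theta}X_\alpha$, and:
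\begin{enumerate}
\item[(1)] if $y$ lies in $L_\alpha$ and $y\in\partial X_\beta$ for some $\beta<\alpha$, then $f$ saturates $y$;
\item[(2)] $f$ agrees with $g_\gamma$ on the edges at every vertex of $X_\gamma$ that lies in $L_{\gamma+1}$.
\end{enumerate}
Here (1) holds because $y$ lies outside every $Z_\beta$ with $\beta<\alpha$. Note also that $a_\gamma$, and all vertices of $P_\gamma$ but the last, lie in $Z_{\gamma+1}\setminus Z_\gamma=L_{\gamma+1}$.

\smallskip\noindent\emph{Saturating the remaining vertices.}
Let $v^-\in\partial X$ be unsaturated by $f$, say $v\in L_\alpha$. We first observe that
\begin{equation}\label{deadend}
v^+\notin X.\tag{3}
\end{equation}
For $\beta<\alpha$ we have $v^-\notin\partial X_\beta$ by (1), and hence $v^+\notin X_\beta$. For $\beta\ge\alpha$ we have $v\in Z_\beta$, and again $v^+\notin X_\beta$.

By (1), $v^-\in\partial X_\beta$ for some $\beta\ge\alpha$, so $Z_\beta$ feeds $(v,k)$ for some $k$. Infinitely many paths $P_\gamma$ were chosen for this pair. By (2), we can shift $f$ by up to $1/k$ along each of them without overloading its first vertex or making a value negative. Shift along finitely many of them, by amounts that exactly saturate $v^-$.

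Do this for all unsaturated vertices of $\partial X$. Apart from their last vertices the paths lie in distinct layers, so the shifts do not interfere. We obtain an $X$-current $f'$ that saturates $\partial X$. By (2), and since no path was chosen at stage $0$, it does not saturate $a_0$.

It remains to check that $f'$ is grounded. An edge of its support that joins two layers is the last edge of one of the paths used. By \eqref{deadend}, no edge of the support leaves the head of such an edge. So every backward ray in the support has a tail inside a single layer $L_\alpha$. There $f'$ differs from $h_\alpha$ on only finitely many edges. By \Lr{tails}, $f'$ is grounded. Thus $(X,f')$ is a hindrance for $w$, a contradiction.
\end{proof}

Let $H$ be the set of all sets of hereditary cardinality less than some sufficiently large regular cardinal. By a \emph{model} we mean an elementary submodel $M$ of $(H,\in)$ with $D,B\in M$; see \cite{Jech,Sou}. Every countable subset of $H$ is contained in a countable model. The union of a chain of models is a model, and every countable element of a model is a subset of it.

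Call a model $M$ \emph{full} if there is a regular uncountable $\theta\in M$ with $|M|<\theta$ and $M\cap\theta\in\theta$. For instance, this holds with $\theta=\nu^+$ if $|M|=\nu$ and $\nu\cup\{\nu\}\subseteq M$.

\begin{corollary}\label{full}
If $M$ is a full model and $w\in M$ is unhindered, then $w-(V\cap M)$ is unhindered.
\end{corollary}

\begin{proof}
Let $\theta$ witness that $M$ is full. Every element of $M$ of size less than $\theta$ is a subset of $M$. So if $|V|<\theta$, the weighting in question is zero. Otherwise, by elementarity, $M$ has as an element a club $\mathcal C$ as in \Lr{deletion}. The family $\mathcal C\cap M$ is directed, has size less than $\theta$, and has union $V\cap M$. Clubs are closed under such unions \cite[Chapter~8]{Jech}, so $V\cap M\in\mathcal C$.
\end{proof}

\begin{definition}
A \emph{piece} of $w$ is a set of the form $(V\cap M)\setminus Z$, where $M$ is a countable model, $Z\subseteq V$, and $w-Z$ is unhindered and belongs to $M$.
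\end{definition}

If $K$ is a piece of $w-Z'$, then $K\setminus Z'$ is a piece of $w$.

\begin{theorem}\label{pieces}
If $w$ is unhindered, then $V$ can be partitioned into pieces of $w$.
\end{theorem}

\begin{proof}
We prove the following by induction on the infinite cardinal $\kappa\le|V|+\aleph_0$; the theorem is the case $Y=V$.
\begin{quote}
For every unhindered $w$ and every $Y\subseteq H$ with $|Y|\le\kappa$, there is a model $M\supseteq Y$ of size $\kappa$ such that $V\cap M$ can be partitioned into pieces of $w$.
\end{quote}
For $\kappa=\aleph_0$, any countable model containing $Y\cup\{w\}$ will do.

Let $\kappa$ be uncountable, of cofinality $\rho$. We may assume $\kappa\subseteq Y$. Write $Y=\bigcup_{\alpha<\rho}Y_\alpha$ with $|Y_\alpha|<\kappa$. If $\kappa$ is singular, fix a continuous strictly increasing sequence $(\nu_\alpha)_{\alpha<\rho}$ of cardinals greater than $\rho$ with supremum $\kappa$, and arrange that $|Y_\alpha|\le\nu_\alpha$.

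We build a continuous increasing chain $(M_\alpha)_{\alpha<\rho}$ with $M_0=\emptyset$, whose other terms are full models of size less than $\kappa$ that have $w$ as an element. Given $M_\alpha$, the weighting $w_\alpha=w-(V\cap M_\alpha)$ is unhindered, by Corollary~\ref{full} if $\alpha>0$.

If $\kappa$ is singular, let $C=\{\nu_\beta:\beta<\rho\}$. If $\kappa$ is regular, let $C$ be the set of ordinals below $\sup(M_\alpha\cap\kappa)$, and put $\nu_\alpha=|M_\alpha\cup Y_\alpha\cup C|+\aleph_0<\kappa$. The induction hypothesis, applied to $\nu_\alpha$ and $w_\alpha$, gives a model
\[
M_{\alpha+1}\supseteq M_\alpha\cup Y_\alpha\cup C\cup\nu_\alpha\cup\{\nu_\alpha,\kappa,w\}
\]
of size $\nu_\alpha$. This model is full. By the remark preceding the theorem, $V\cap(M_{\alpha+1}\setminus M_\alpha)$ can be partitioned into pieces of $w$.

At a limit $\alpha<\rho$, the union $M_\alpha$ is full as well. If $\kappa$ is regular, then $|M_\alpha|<\kappa$ and $M_\alpha\cap\kappa\in\kappa$. If $\kappa$ is singular, then $|M_\alpha|=\nu_\alpha$ and $\nu_\alpha\cup\{\nu_\alpha\}\subseteq M_\alpha$. Finally, take $M=\bigcup_{\alpha<\rho}M_\alpha$.
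\end{proof}

\section{Orthogonal pairs in arbitrary networks}\label{sec:orth}

We do not claim that a piece induces an unhindered web. Instead we apply \Lr{serve} in the whole graph, and use elementarity to keep the outcome inside the piece.

\begin{lemma}\label{local}
If $K$ is a piece of $w$, then some current supported inside $K$ saturates all vertices of $V^+$ lying in $K$.
\end{lemma}

\begin{proof}
Let $K=(V\cap M)\setminus Z$ as in the definition, and put $w_0=w-Z$. We may assume that $V^+\cap M$ is non-empty. List its vertices as $a_0,a_1,\dots$, each infinitely often.

Given an unhindered $w_n\in M$, apply \Lr{serve} to $w_n$ and $a_n$. By elementarity, the resulting current $h_n$ and weighting $w_{n+1}$ can be chosen in $M$. For every $n$,
\[
d_{h_0}+\dots+d_{h_n}+w_{n+1}\le w_0,
\]
with equality on $V^+$. Also $w_n(a)\to0$ for each $a\in V^+\cap M$. So $h=\sum h_n$ is a current for $w_0$ that saturates $V^+\cap M$.

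Restrict $h$ to the edges at $V^+\cap M$. For $a\in V^+\cap M$, the set $\{y:h_n(ay)>0\}$ is a countable element of $M$, and hence a subset of $M$. Thus both ends of every edge in the remaining support lie in $M$. They have positive weight in $w_0$, so they lie in $K$.
\end{proof}

\begin{proof}[Proof of \Tr{link}(i)]
Partition $V$ as in \Tr{pieces} and add up the currents given by \Lr{local}. This yields a current $g$ that saturates $V^+$. Let $h$ be its restriction to $E$. For $a\in A$ the idle edge carries nothing, so $d_h^+(a)=w(a)$. For $v\notin A\cup B$ we have
\[
d_h^-(v)\le w(v)-g(v^+v^-)=d_h^+(v),
\]
and for $v\in B$ we have $d_h^-(v)\le w(v)$. Apply \Lr{trace} with $\sigma=w$ on $A$ and $\tau=w$ on $B$, both zero elsewhere. The resulting stream is a $1$-linkage.
\end{proof}

This establishes \Tr{main}(i), and with it Conjecture~\ref{conj} and Corollary~\ref{cor}.

\section{Mundane flows}\label{sec:mundane}

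It remains to prove \Tr{link}(ii). We start with a consequence of the finite MFMC theorem; compare \cite[Theorem~7.5]{ABGPS}. A set $S\subseteq V$ \emph{separates} $A_0$ from $B$ if it meets every $A_0$--$B$ path.

\begin{lemma}\label{finite}
Let $u:V\to\R_+$, $A_0\subseteq A$ and $m\in\R$. Suppose that $u[S]>m$ for every $S$ separating $A_0$ from $B$. Then some stream consisting of finitely many $A_0$--$B$ paths has vertex loads at most $u$ and total weight greater than $m$.
\end{lemma}

\begin{proof}
Suppose not. For finite $W\subseteq V$, let $\mathcal F_W$ be the family of sets $S\subseteq V$ that satisfy $u[S]\le m$ and meet all $A_0$--$B$ paths in $D[W]$. It is non-empty by the finite MFMC theorem for vertex capacities \cite{FF}. The families $\mathcal F_W$ are closed in the compact space $\{0,1\}^V$, and they shrink as $W$ grows. So they have a common member, which contradicts the hypothesis.
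\end{proof}

\begin{lemma}\label{hall}
In an unhindered weighted web, $w[S]\ge w[A_0]$ whenever $S$ separates a finite set $A_0\subseteq A$ from $B$.
\end{lemma}

\begin{proof}
We may assume $w[S]<\infty$. Let $X$ be the set of all $v^+$ such that $v$ is reachable from $A_0\setminus S$ in $D-S$; no such $v$ is in $B$. Put the value $w(v^-)$ on the idle edge at each $v^+\in X$. This is a grounded $X$-current, with surplus at least $w[A_0\setminus S]$ and deficit at most $w[S\setminus A]$. By \Lr{deficit}, $w[A_0\setminus S]\le w[S\setminus A]$, and the claim follows.
\end{proof}

\begin{proof}[Proof of \Tr{link}(ii)]
By \Tr{pieces} it suffices to treat a single piece $K=(V\cap M)\setminus Z$. We need a mundane stream of $A$--$B$ paths inside $K$, with vertex loads at most $w$ and with load $\lambda w(a)$ on each $a\in A\cap K$. Let $a_1,a_2,\dots$ be the finite or infinite list of the vertices of $A\cap K$ of positive weight, and put $A_n=\{a_k:k\le n\}$.

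Let $w'$ be the weight function on $V$ obtained from $w$ by setting it to zero on $Z$. It defines the unhindered weighting $w-Z$. Since $A\cap B=\emptyset$, it can be recovered from that weighting, so $w'\in M$. By Lemmas~\ref{finite} and~\ref{hall}, some stream of finitely many $A_n$--$B$ paths has vertex loads at most $w'$ and total weight greater than $w[A_n]-1/n$. By elementarity there is such a stream in $M$, and its paths then lie in $K$.

Let $\ell_k^n(v)$ be the weight of those paths of this stream that start at $a_k$ and contain $v$. Then $\sum_k\ell_k^n\le w$. Moreover, $\ell_k^n(a_k)>w(a_k)-1/n$ for $k\le n$. As $K$ is countable, we may pass to a subsequence of the indices $n$ along which every $\ell_k^n$ converges pointwise, say to $\ell_k$. Then $\sum_k\ell_k\le w$.

The limit may lose weight on separating sets of infinite weight, so we give each $a_k$ a small share of every vertex. Fix $\lambda'\in(\lambda,1)$ and put
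\[
u_k=\lambda'\ell_k+(1-\lambda')2^{-k}w\quad\text{on }K,\qquad u_k=0\quad\text{elsewhere}.
\]
Then $\sum_ku_k\le w$. Let $S$ separate $a_k$ from $B$. If $w[S\cap K]=\infty$, then $u_k[S]=\infty$. Otherwise dominated convergence gives
\[
\ell_k[S\cap K]=\lim_n\ell_k^n[S\cap K]\ge\lim_n\ell_k^n(a_k)=w(a_k).
\]
In both cases $u_k[S]>\lambda w(a_k)$. By \Lr{finite} and scaling, there is a mundane stream of $a_k$--$B$ paths with vertex loads at most $u_k$ and total weight exactly $\lambda w(a_k)$. The sum of these streams over $k$ is as required.
\end{proof}

This completes the proofs of Theorems~\ref{link}, \ref{vertex} and~\ref{main}.

The two parts of \Tr{main} use the same cut but different flows, and the error in (ii) is a fixed proportion of each capacity. We have not been able to decide the following refinements.

\begin{problem}
Can the flow in \Tr{main}(i) be chosen so that finite paths carry a proportion at least $1-\varepsilon$ of it on every edge of $F$? Does \Tr{main}(ii) remain true if $\varepsilon$ is allowed to depend on the edge?
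\end{problem}

\end{document}
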